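\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\KL}{\mathrm{KL}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]

\begin{document}

\title{Domino Shuffling and the Local Equilibrium Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study domino shuffling as a growth process on the whole plane, started from
an arbitrary large-scale shape. Suppose that the initial tiling has no
oscillations on intermediate scales. We show that at later times, including
times after shocks have formed, the tiling near a typical point of non-extremal
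slope is distributed according to the Gibbs measure of that slope. As a
consequence, every ergodic initial state of non-extremal slope converges to a
Gibbs measure, and we obtain a classification of the translation-invariant
stationary measures. The results hold for every bias, and the two convergence
theorems hold for all periodic weights. The proof needs no formula for the law
of the tiling and no smoothness of the limiting shape. It rests on the fact that
shuffling and its time reversal are both contractions in the supremum norm.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Take a domino tiling of the plane and shuffle it. That is, delete the pairs of
dominoes that are about to collide, slide the other dominoes one step, and fill
each 2-by-2 hole with a horizontal pair with probability $p$ and a vertical pair
with probability $1-p$. The bias $p\in(0,1)$ is fixed.

Inside an Aztec diamond this procedure, due to Elkies, Kuperberg, Larsen and
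Propp \cite{EKLP}, gives an exact equilibrium sample at every step. Jockusch,
Propp and Shor \cite{JPS} used it to prove the Arctic Circle Theorem. They
observed that the edge of a frozen region moves as a one-dimensional exclusion
process, classified the translation-invariant stationary measures of that
process, and then followed Rost \cite{Rost} in showing that the process is
locally described by those measures. In this article we carry out the same
program for the two-dimensional process itself. For a general initial tiling no
formula for the law at later times is known, and the large-scale shape develops
creases, or shocks. We will show that local equilibrium holds nevertheless.

To state this precisely, call a vertex of $\Z^2$ even or odd according to the
sum of its coordinates. A {\bf height function} is a map $h:\Z^2\to\Z$ such
that, for every even $v$,
\begin{equation}
\label{eq:height}
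h(v\pm e_1)-h(v)\in\{1,-3\},\qquad h(v\pm e_2)-h(v)\in\{-1,3\}.
\end{equation}
An edge along which $h$ changes by $\pm3$ is {\bf covered}. Every unit square
has exactly one covered side, and gluing the squares along these sides gives a
domino tiling $\eta$. Each tiling comes from a height function that is unique up
to an additive constant \cite{Thurston}. Heights at diagonal neighbors differ by
$\pm2$, so large-scale slopes lie in the square
\[
\cN=\{s:\ |s_1|+|s_2|\le2\}.
\]
A slope in the interior of $\cN$ is called {\bf non-extremal}.

Give horizontal dominoes weight $\sqrt p$ and vertical dominoes weight
$\sqrt{1-p}$. A law on tilings is a {\bf Gibbs measure} if, given the heights
outside any finite square, the law inside is proportional to the product of the
weights. For each non-extremal $s$ there is a unique ergodic Gibbs measure
$\mu_s$ of slope $s$ \cite{Sheffield}, and it is known explicitly \cite{KOS}.

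Fix an even integer $\ell\ge4$ and put $\Gamma=\ell\Z^2$. Write
$[z]=\ell\lfloor z/\ell\rfloor$ for the rounding of a point $z$ to $\Gamma$, write
$\theta_x\eta$ for the tiling $\eta$ seen from $x$, and put
$\Lambda_r=\{0,\dots,r\}^2$. A sequence of height functions $h^n$ is
{\bf regular} with profile $u_0$ if $h^n([ny])/n\to u_0(y)$ locally uniformly
and, for every bounded measurable set $A$,
\begin{equation}
\label{eq:regular}
\lim_{r\to\infty}\ \limsup_{n\to\infty}\ \int_A \frac1r\max_{z\in\Lambda_r}
\bigl|h^n([ny]+z)-h^n([ny])-\nabla u_0(y)\cdot z\bigr|\,dy=0 .
\end{equation}
This rules out oscillations of the slope on scales between $1$ and $n$. It puts
no condition on the microscopic pattern. For instance, if $u_0$ is any Lipschitz
function with gradient in $\cN$, then any $h^n$ within a bounded distance of
$nu_0(\cdot/n)$ is regular, by Rademacher's theorem.

Shuffling acts naturally on height functions. It exchanges the roles of even and
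odd vertices, so we follow it by a unit translation and call the combination a
{\bf round}. Let $h^n_t$ be the result of applying $t$ rounds to $h^n$, and let
$\eta^n_t$ be its tiling. Our main result is the Local Equilibrium Theorem:

\begin{theorem}
\label{thm:main}
Let $h^n$ be regular, and let $t_n\to\infty$ with $t_n=O(n)$. Suppose that
$\E\, h^n_{t_n}([ny])/n\to u(y)$ locally uniformly. Let $A$ be a bounded measurable
set on which $\nabla u$ is non-extremal. Then for every function $\varphi$ of
finitely many dominoes,
\[
\int_A\Bigl|\,\E\,\varphi\bigl(\theta_{[ny]}\eta^n_{t_n}\bigr)
-\mu_{\nabla u(y)}(\varphi)\Bigr|\,dy\longrightarrow0 .
\]
\end{theorem}

The hypothesis on the mean heights always holds along subsequences, since they
are uniformly Lipschitz. For $p=\frac12$ and $t_n=\lfloor nt\rfloor$, Zhang
\cite{Zhang} proved that the whole sequence converges, and that $u$ is given by
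the viscosity solution of a Hamilton--Jacobi equation. Note that
Theorem~\ref{thm:main} assumes no smoothness of $u$ or of the earlier shapes.
Some hypothesis like \eqref{eq:regular} is needed, because an oscillation whose
wavelength is much larger than $t_n$ has no time to disappear.

We will deduce Theorem~\ref{thm:main} from a statement about entropy on a torus.
For $n$ a multiple of $\ell$, let $\cH_n$ be the set of height functions with
period $n$ in both directions. For $h\in\cH_n$ let $W(h)$ be the product of the
weights of the dominoes in one period. The {\bf free energy} of a finitely
supported law $\nu$ on $\cH_n$ is
\[
F(\nu)=n^{-2}\bigl(H(\nu)+\E_\nu\log W\bigr),
\]
where $H$ is Shannon entropy. (With this sign, equilibrium maximizes $F$.) Let
$\sigma(s)$ be the equilibrium free energy per site at slope $s$, and for a
periodic profile $u$ put
\[
\cE(u)=\int_{[0,1]^2}\sigma(\nabla u(y))\,dy .
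\]

\begin{theorem}
\label{thm:entropy}
In the setting of Theorem~\ref{thm:main}, suppose that $h^n\in\cH_n$ and that the
shuffling takes place on the torus $\Z^2/n\Z^2$. Then the free energy of the law
of $h^n_{t_n}$ converges to $\cE(u)$.
\end{theorem}

In other words, the law has asymptotically the largest free energy that its shape
allows.

Theorem~\ref{thm:main} also determines the ergodic theory of shuffling. Call a
tiling a {\bf staircase} if its height function increases by $2$ at every step in
one of the four diagonal directions. We will see that shuffling merely translates
such a tiling. Call a measure {\bf translation-invariant} if it is invariant under
translation by every even vector, and {\bf stationary} if it is preserved by a
round.

\begin{theorem}
\label{thm:ergodic}
{\rm(a)} If the initial law is $\Gamma$-invariant and ergodic, with non-extremal
slope $s$, then the law after $t$ rounds converges weakly to $\mu_s$ as
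$t\to\infty$.

{\rm(b)} The translation-invariant stationary measures are precisely the mixtures
of the measures $\mu_s$ and of translation-invariant measures on staircases.
\end{theorem}

Since $\ell$ is arbitrary, part (a) applies to every periodic initial tiling of
non-extremal slope. Part (b) is the two-dimensional counterpart of Theorem~3 of
\cite{JPS}. The coupling used there breaks down for $p>\frac12$, while the
present argument treats all $p$ alike.

Here is the plan of the article. Section~\ref{sec:shuffling} describes shuffling
and its reversal in terms of heights. Section~\ref{sec:reduction} reduces
Theorems~\ref{thm:main} and~\ref{thm:ergodic} to Theorem~\ref{thm:entropy}.
Section~\ref{sec:counting} collects equilibrium estimates.
Section~\ref{sec:monotonicity} proves three facts about the evolution of the free
energy; the last of them, Proposition~\ref{prop:key}, is the main new idea.
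Section~\ref{sec:identification} proves Theorem~\ref{thm:entropy}.
Section~\ref{sec:weights} treats periodic weights, and
section~\ref{sec:conclusion} discusses what remains open.

The closest earlier work is of two kinds. On the side of two-dimensional growth,
it is known that Gibbs measures are preserved by shuffling and by related
processes \cite{Toninelli,Zhang,CT1,CT2}, and the evolution of the large-scale
shape is known \cite{Zhang}. Local statistics have been found for special initial
conditions under which the law stays determinantal \cite{CEP,BF}. We know of no
earlier proof, for shuffling or for these related processes, that the Gibbs
measures are the only translation-invariant stationary states, or that general
initial states approach them.

On the side of particle systems, Yau's relative entropy method \cite{Yau} gives
local equilibrium for as long as the macroscopic solution is smooth. Beyond
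shocks, local equilibrium is known for attractive systems with one conserved
quantity \cite{Rez,Landim}, and Kosygina \cite{Kosygina} proved the analogue of
Theorem~\ref{thm:entropy} for exclusion processes. Those results rest on a
coupling under which the number of discrepancies cannot increase, as does
\cite{JPS}. For shuffling the conserved slope has two components and we have no
such coupling. Moreover the Hamiltonian is neither convex nor concave
\cite{Zhang}, so there is no Hopf--Lax formula. Our use of entropy production goes
back to \cite{Holley,GPV}, the gluing of equilibrium boxes is from \cite{CKP},
and time reversal is a familiar tool in the large deviations of exclusion
processes \cite{Varadhan}.

\section{Shuffling}
\label{sec:shuffling}

We recall the description of shuffling by heights \cite{EKLP,Zhang}. Let $v$ be
even, and write
\[
a=h(v+e_1),\quad a'=h(v-e_1),\quad b=h(v+e_2),\quad b'=h(v-e_2).
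\]
A shuffle keeps the odd heights. Independently for each even $v$, it replaces
$h(v)$ by
\begin{equation}
\label{eq:forward}
\begin{cases}
\min(a,a')+1&\text{with probability }p,\\
\max(b,b')-1&\text{with probability }1-p.
\end{cases}
\end{equation}
Consecutive terms of the cycle $a,b,a',b'$ differ by $\pm2$, so there are only
four cases. The table gives the value at $v$ and the covered edges at $v$, before
and after the shuffle.
\begin{center}
\begin{tabular}{l|l|l}
neighbors & before & after\\ \hline
$a=a'$, $b\ne b'$ & $a-1$: one vertical edge & $a+1$: the opposite edge\\[2pt]
$b=b'$, $a\ne a'$ & $b+1$: one horizontal edge & $b-1$: the opposite edge\\[2pt]
$b=b'=a+2=a'+2$ & $a-1$: both vertical edges, or & $a+1$: none\\
 & $a+3$: both horizontal edges & \\[2pt]
$a=a'=b+2=b'+2$ & $b+1$: none & $b+3$: both vertical edges, or\\
 & & $b-1$: both horizontal edges
\end{tabular}
\end{center}
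A covered vertical edge lies in a horizontal domino. Thus the first two rows are
sliding, the third is destruction, and the fourth is creation. The new function
satisfies \eqref{eq:height} at the odd vertices instead of the even ones. We
complete the round by replacing it with its translate by $e_1$, so that the value
at $x+e_1$ becomes the value at $x$.

A {\bf backward round} undoes the translation and then replaces each even height
by
\begin{equation}
\label{eq:backward}
\begin{cases}
\max(a,a')-1&\text{with probability }p,\\
\min(b,b')+1&\text{with probability }1-p.
\end{cases}
\end{equation}
This reads the table from right to left. Let $S$ and $R$ be the transition
kernels of a forward and a backward round.

\begin{proposition}
\label{prop:contract}
Run two copies of the forward process, or two copies of the backward process,
with the same coins. If $|h_0-\tilde h_0-c|\le K$ within distance $2t$ of $x$,
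for some constant $c$, then $|h_t(x)-\tilde h_t(x)-c|\le K$. One round changes
each height by at most $5$. For a deterministic initial condition,
\[
\mathrm{Prob}\bigl[\,|h_t(x)-\E h_t(x)|\ge\lambda\,\bigr]\le2e^{-\lambda^2/8t}.
\]
\end{proposition}

\begin{proof}
The expressions in \eqref{eq:forward} and \eqref{eq:backward} are increasing in
the neighboring heights and commute with adding constants. This gives the first
claim, and the second is read from the table. Changing all the coins of one
round changes the heights at the end of that round by at most $4$, and hence all
later heights by at most $4$. The bounded differences inequality gives the last
claim.
\end{proof}

In particular, under the hypotheses of Theorem~\ref{thm:entropy}, a union bound
shows that $h^n_{t_n}([ny])/n\to u(y)$ uniformly, in probability.

\begin{proposition}
\label{prop:balance}
For all $h,h'\in\cH_n$ and $t\ge0$,
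\begin{equation}
\label{eq:balance}
W(h)\,S^t(h,h')=W(h')\,R^t(h',h).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to take $t=1$. Every edge has exactly one even endpoint, so both
sides factor over the even vertices. In the first two rows of the table the
weight is unchanged and there is no randomness. In the third row the destroyed
pair has weight $p$ or $1-p$, which is the probability that the backward round
recreates it. The fourth row is the same with the directions exchanged.
\end{proof}

Note also that, given the heights that are kept, the new heights are independent
and have the conditional law determined by $W$.

\section{Reduction}
\label{sec:reduction}

From now on $r$ denotes a multiple of $\ell$, and $C$ denotes constants that do
not depend on $n$ or $r$. All laws on $\cH_n$ that we consider satisfy
$|h(0)|\le Cn$, so their free energies are bounded.

A {\bf box} is a set $\Lambda=x+\Lambda_r$ with $x\in\Gamma$. Let $Z(\Lambda;h)$ be
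the total weight of the height functions that agree with $h$ off the interior of
$\Lambda$, where we count only the covered edges that meet the interior. To
{\bf resample} $\Lambda$ is to choose one of these functions with probability
proportional to its weight. On the torus of side $n$, a {\bf grid} is a
$\Gamma$-translate of the standard array of $\lfloor n/r\rfloor^2$ adjacent boxes.
Its {\bf skeleton} is the set of vertices interior to none of these boxes. The
skeleton is connected and has $O(n^2/r+rn)$ vertices. An average over all grids
counts every box equally often.

For a law $\pi$ on tilings, let $r^2\Phi_r(\pi)$ be the entropy of the set of
covered edges in $\Lambda_r$, plus the expected logarithm of their total weight
(the product of their weights). The function $\Phi_r$ is continuous and concave.
If $\pi$ is $\Gamma$-invariant, then $\Phi(\pi)=\lim_r\Phi_r(\pi)$ exists, and
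$\pi$ has a mean slope $s(\pi)\in\cN$.

We use the following known facts, which hold for arbitrary $\Gamma$-periodic
positive weights. The first is the variational principle of Cohn, Kenyon and
Propp \cite{CKP}; for general weights see \cite{Sheffield,Kuchumov,LT}. The second
is from \cite[Chapters 6--9]{Sheffield} and \cite{KOS}. There is a continuous
concave function $\sigma$ on $\cN$ with these properties.
\begin{itemize}
\item[(i)] If $h_r$ are height functions and $h_r([ry])/r\to g_0(y)$ uniformly on
$[0,1]^2$, then
\[
r^{-2}\log Z(\Lambda_r;h_r)\longrightarrow\max_g\int_{[0,1]^2}\sigma(\nabla g),
\]
where $g$ ranges over the Lipschitz functions with gradient in $\cN$ that agree
with $g_0$ on the boundary. If $g_0$ is affine with slope $s$, the maximum is
$\sigma(s)$.
\item[(ii)] Every $\Gamma$-invariant law $\pi$ satisfies
$\Phi(\pi)\le\sigma(s(\pi))$. If $s(\pi)=s$ is non-extremal, equality holds exactly
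when $\pi=\mu_s$. The measure $\mu_s$ is an extreme point of the set of all Gibbs
measures.
\end{itemize}

We first show that maximal free energy forces local equilibrium.

\begin{proposition}
\label{prop:criterion}
Let $\nu_n$ be laws on $\cH_n$ under which $h([ny])/n\to u(y)$ uniformly, in
probability. Then $\limsup F(\nu_n)\le\cE(u)$. If $F(\nu_n)\to\cE(u)$, then
\[
\int_A\bigl|\nu_n(\varphi\circ\theta_{[ny]})-\mu_{\nabla u(y)}(\varphi)\bigr|\,dy\to0
\]
for every function $\varphi$ of finitely many dominoes, where $A$ is the part of
$[0,1]^2$ on which $\nabla u$ is non-extremal.
\end{proposition}

\begin{proof}
Let $y$ be uniform on the unit torus, and let $\pi_n(y)$ be the law of
$\theta_{[ny]}\eta$ under $\nu_n$. By compactness we may assume that
$(y,\pi_n(y))$ converges in distribution to a pair $(y,\pi)$. Put
$\bar\pi_y=\E[\pi\mid y]$. A shift of $y$ by $O(1/n)$ has no effect in the limit, so
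$\bar\pi_y$ is $\Gamma$-invariant for almost every $y$. Summation by parts against
a smooth function of $y$ shows that $s(\bar\pi_y)=\nabla u(y)$.

A height function is determined by $h(0)$, the covered edges in the boxes of a
grid, and the states of $O(rn)$ further edges. Subadditivity of entropy, averaged
over grids, therefore gives
\[
F(\nu_n)\le\int\Phi_r(\pi_n(y))\,dy+C/r+o(1).
\]
The integral tends to $\E\,\Phi_r(\pi)$, which is at most
$\int\Phi_r(\bar\pi_y)\,dy$ by concavity. Letting $r\to\infty$ and using (ii), we get
\[
\limsup F(\nu_n)\le\int\Phi(\bar\pi_y)\,dy\le\cE(u).
\]

Now suppose that $F(\nu_n)\to\cE(u)$. By (ii), $\bar\pi_y=\mu_{\nabla u(y)}$ for
almost every $y\in A$. We claim that $\pi$ is almost surely a Gibbs measure. Fix
$r$, and let $\nu_n'$ be obtained from $\nu_n$ by resampling all the boxes of a
grid. The limiting profile is unchanged. So the first part of the proof shows that
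\[
n^{-2}\,\KL(\nu_n\,\|\,\nu_n')=F(\nu_n')-F(\nu_n)\longrightarrow0
\]
for any choice of grids, where $\KL$ is relative entropy. Given the skeleton,
$\nu_n'$ is a product over boxes. Hence $\KL(\nu_n\|\nu_n')$ is at least the sum,
over boxes, of the relative entropy of the marginal of $\nu_n$ on the box with
respect to its resampled version. Average over grids and apply Pinsker's
inequality. It follows that almost surely the marginal of $\pi$ on any fixed box
is unchanged by resampling. This proves the claim.

For almost every $y\in A$ we have now written $\mu_{\nabla u(y)}$ as an average of
Gibbs measures. By extremality, $\pi=\mu_{\nabla u(y)}$ almost surely on the event
$y\in A$. The law of $y$ does not depend on $n$, so the convergence in
distribution applies to bounded test functions that are measurable in $y$ and
continuous in $\pi$. Apply it to
$1_A(y)\,|\pi(\varphi)-\mu_{\nabla u(y)}(\varphi)|$.
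\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:entropy} implies Theorem~\ref{thm:main}]
Choose a multiple $M$ of $\ell$ so large that $[-M,M]^2$ contains all points
within distance $1+2\sup_n t_n/n$ of $A$. Extend the restriction of $h^n$ to
$[-Mn,Mn]^2$ to the whole plane by repeated reflection in the sides. These
reflections preserve \eqref{eq:height}, so we obtain height functions of period
$4Mn$. The new sequence is again regular.

Shuffle it on the torus of side $4Mn$. By the finite speed of propagation in
Proposition~\ref{prop:contract}, the law at time $t_n$ near $nA$ is the same as
for the original process. Every subsequence has a further subsequence along which
the mean profile on the torus converges, and after rescaling the limit agrees
with $u$ near $A$. Theorem~\ref{thm:entropy} and
Proposition~\ref{prop:criterion} give the conclusion along this subsequence, and
hence along the whole sequence.
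\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:main} implies Theorem~\ref{thm:ergodic}]
For (a), sample a tiling from the initial law and let $h$ be its height function,
with $h(0)=0$. By the ergodic theorem and the Lipschitz property,
$\max_{|z|\le r}|h(z)-s\cdot z|=o(r)$ almost surely. The integrand in
\eqref{eq:regular} is a local function of $\theta_{[ny]}\eta$, and its mean tends to
$0$ as $r\to\infty$. So by the ergodic theorem again, the constant sequence
$h^n=h$ is almost surely regular, with profile $s\cdot y$.

Fix such an $h$ and take $t_n=n$. For $x\in\Gamma$ with $|x|=O(n)$,
Proposition~\ref{prop:contract} gives
\[
|\E h_n(x)-\E h_n(0)-s\cdot x|\le\max_{|z|\le2n}|h(x+z)-h(z)-s\cdot x|=o(n).
\]
So every subsequential limit $u$ is affine with slope $s$.Theorem~\ref{thm:main}, with $A$ the unit square, shows that the spatial average of
$\E[\varphi(\theta_{[ny]}\eta_n)\mid h]$ tends to $\mu_s(\varphi)$. Now average over
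$h$. The law of $\eta_n$ is $\Gamma$-invariant, so
$\E\,\varphi(\eta_n)\to\mu_s(\varphi)$.

For (b), note first that $\mu_sS^t\to\mu_s$ by (a). Since $S$ is continuous in the
weak topology, $\mu_s$ is stationary. Next, suppose that $h(x+e_1+e_2)=h(x)+2$ for
all $x$. Then $b=a'+2$ and $a=b'+2$ at every even $v$, and only the first two rows
of the table occur. In both, $h(v)=a-1$ and the new value is $a'+1$. Thus the
shuffle sends $h$ to $h(\cdot-e_1)+1$. Reflecting, we see that a round acts on each
of the four families of staircases as an even translation. Hence all the measures
listed in (b) are stationary.

Conversely, decompose a translation-invariant measure $\nu$ into $\Gamma$-ergodic
components. A component whose slope lies on the boundary of $\cN$ has mean
increment $2$ in some diagonal direction, so it is carried by staircases.
Together these components form the restriction of $\nu$ to the staircases, which
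is translation-invariant and so stationary. Each other component converges to some
$\mu_s$, by (a). So $\nu S^t$ converges to a mixture of the stated kind. If $\nu$ is
stationary, it equals this mixture.
\end{proof}

\section{Counting Tilings}
\label{sec:counting}

For $h\in\cH_n$ and $r\le n$, define
\[
\Theta_r(h)=\int_{[0,1]^2}r^{-2}\log Z([ny]+\Lambda_r;h)\,dy .
\]
This measures the free energy available to $h$ through changes on scale $r$. We
write $\epsilon_{r,n}=C(1/r+r/n)$ for the error that comes from the skeleton, with
$C$ large enough for each use below.

\begin{proposition}
\label{prop:boxes}
{\rm(a)} Every law $\nu$ satisfies $F(\nu)\le\E_\nu\Theta_r+\epsilon_{r,n}$.

{\rm(b)} For every $h$ there is a law $\tilde\nu$, carried by the functions within
distance $6r$ of $h$, with $F(\tilde\nu)\ge\Theta_r(h)-\epsilon_{r,n}$.

{\rm(c)} For each $K$ there is a function $\omega_K(r)$, tending to $0$ as
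$r\to\infty$ and independent of $n$, such that $\|h-\tilde h\|_\infty\le K$ implies
$|\Theta_r(h)-\Theta_r(\tilde h)|\le\omega_K(r)$.

{\rm(d)} If $h^n\in\cH_n$ is regular with profile $u_0$, then
$\lim_r\limsup_n|\Theta_r(h^n)-\cE(u_0)|=0$.
\end{proposition}

\begin{proof}
Fix a grid. The entropy of the heights on the skeleton and the logarithm of the
weight of its edges are both $O(n^2/r+rn)$. Given these heights, the entropy plus
the mean log-weight of the rest is at most $\sum_\Lambda\log Z(\Lambda;h)$, with
equality when all the boxes are resampled. Averaging over grids gives (a).
Choosing the best grid and resampling it gives (b).

If (c) failed, there would be pairs of height functions at distance at most $K$,
on boxes of sides $r\to\infty$, whose values of $r^{-2}\log Z$ stay apart. After we
subtract constants and pass to a subsequence, both members of the pair have the
same scaling limit. This contradicts (i).

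The same compactness argument, with the affine case of (i) and the continuity of
$\sigma$, gives the following. For each $\epsilon>0$ there is a $\delta>0$ such
that, for all large $r$ and all $s\in\cN$, we have
$|r^{-2}\log Z(\Lambda_r;h)-\sigma(s)|\le\epsilon$ whenever $h$ is within $\delta r$
of an affine function of slope $s$ on $\Lambda_r$. Together with
\eqref{eq:regular}, this proves (d).
\end{proof}

For a periodic profile $u$, define the {\bf tube}
\[
B(u,\delta)=\{h\in\cH_n:\ |h(x)-nu(x/n)|\le\delta n\ \text{ for all }x\}.
\]
For $B\subset\cH_n$ write $Z(B)=\sum_{h\in B}W(h)$. The next statement is the
variational principle on the torus.

\begin{proposition}
\label{prop:tubes}
Suppose that $g^n\in\cH_n$ and $g^n([ny])/n\to u(y)$ uniformly. Then
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \bigl|n^{-2}\log Z(B(u,\delta))-\cE(u)\bigr|=0 .
\]
\end{proposition}

\begin{proof}
The largest free energy of a law carried by $B$ is $n^{-2}\log Z(B)$. If the upper
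bound failed, we could take the maximizing laws along a sequence with $\delta\to0$
and $n\to\infty$, and this would contradict Proposition~\ref{prop:criterion}.

For the lower bound, take $r=\ell\lfloor\delta n/12\ell\rfloor$ and apply
Proposition~\ref{prop:boxes}(b) to $g^n$. For large $n$ the resulting law is
carried by $B(u,\delta)$, and its free energy is at least $\Theta_r(g^n)-C\delta$.
Apply (i) to each box $[ny]+\Lambda_r$, using $u$ itself as a competitor, and
integrate over $y$. This gives $\liminf_n\Theta_r(g^n)\ge\cE(u)$.
\end{proof}

\section{Monotonicity Properties of the Free Energy}
\label{sec:monotonicity}

It may help to explain first why shocks are the difficulty. We will see that the
free energy of the law never decreases. If $\cE$ were conserved by the macroscopic
evolution, a law that started with the maximal free energy for its shape would
therefore keep it. But $\cE$ can increase once shocks appear. We must then show
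that the tiling really acquires all of the additional free energy, instead of
(say) emitting ripples of intermediate wavelength from the shocks.

The way around this is to run time backward. By \eqref{eq:balance}, the density of
the law at time $t$ with respect to $W$ is essentially the probability that the
backward process returns to the initial shape. This probability may be
exponentially small, and we never compute it. But the backward process is a
contraction, so any two tilings with the same shape have about the same chance of
returning. The forward law therefore cannot favor some of them over the others.

We begin with the entropy production. Let $P$ be the kernel that keeps the odd
heights and resamples the even heights from their conditional law under $W$. Put
\[
D(\nu)=n^{-2}\,\KL(\nu\,\|\,\nu P)\ge0 .
\]

\begin{proposition}
\label{prop:production}
$F(\nu S)=F(\nu)+D(\nu)$.
\end{proposition}

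\begin{proof}
Let $g$ denote the odd heights, and let $Z_g$ be the total weight of the height
functions that extend $g$. By the table, $Z_g$ is also the total weight of the
possible outcomes of a shuffle from $g$. Under both $\nu P$ and $\nu S$, the
conditional law given $g$ is proportional to $W$. So $n^2F(\nu P)$ and
$n^2F(\nu S)$ both equal $H(g)+\E\log Z_g$. Finally, $F(\nu P)-F(\nu)=D(\nu)$.
\end{proof}

After a round, the freshly chosen heights sit at the odd vertices. Thus $\nu S$ is
unchanged when any set of odd heights is resampled from its conditional law under
$W$. We say that a law with this property is {\bf odd-balanced}. For such laws,
small entropy production reverses the inequality of
Proposition~\ref{prop:boxes}(a).

\begin{proposition}
\label{prop:reverse}
For each $r$ there is a constant $C_r$ such that every odd-balanced law satisfies
\[
F(\nu)\ge\E_\nu\Theta_r-\epsilon_{r,n}-C_rD(\nu).
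\]
\end{proposition}

\begin{proof}
First consider a single box with fixed boundary heights. Let $\gamma$ be the law
obtained by resampling it. For a law $\kappa$ on its interior heights, let
$d(\kappa)$ be the relative entropy of $\kappa$ with respect to the law obtained by
resampling only the even interior heights.

If $\kappa$ is odd-balanced and $d(\kappa)=0$, then $\kappa/\gamma$ is unchanged by
altering the height at one vertex. Such moves connect all the height functions
with the given boundary values \cite{Thurston,EKLP}, so $\kappa=\gamma$. Both
$d(\kappa)$ and $\KL(\kappa\|\gamma)$ are continuous in $\kappa$, and there are
finitely many boundary conditions up to constants. By compactness there is a
$C_r$ such that
\begin{equation}
\label{eq:onebox}
\KL(\kappa\,\|\,\gamma)\le1+C_r\,d(\kappa)\qquad\text{for all odd-balanced }\kappa .
\end{equation}

Now fix a grid and number its boxes $\Lambda^1,\Lambda^2,\dots$. Let $\kappa_i$ be
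the conditional law of the interior of $\Lambda^i$ given the skeleton and the
earlier boxes. It is odd-balanced. Let $\gamma_i$ be the corresponding resampled
law. By the chain rule for entropy,
\[
n^2F(\nu)\ge\sum_i\E\bigl[\log Z(\Lambda^i;h)-\KL(\kappa_i\,\|\,\gamma_i)\bigr]
-O(n^2/r+rn).
\]

Next expand $\KL(\nu\|\nu P)$ by the chain rule. Condition on all the odd heights,
then reveal the even heights on the skeleton, and then reveal those in the boxes
in order. The term belonging to $\Lambda^i$ differs from $\E\,d(\kappa_i)$ only in
that it also conditions on the odd heights inside the later boxes. The reference
law does not depend on these heights, so by convexity of relative entropy this
term is at least $\E\,d(\kappa_i)$. Hence $\sum_i\E\,d(\kappa_i)\le n^2D(\nu)$.
Combine this with \eqref{eq:onebox} and average over grids.
\end{proof}

We now make the time-reversal argument precise.

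\begin{proposition}
\label{prop:key}
Let $\nu$ be carried by $B(u_0,\delta)$. Let $u$ be any periodic profile for which
$B(u,\delta)$ is nonempty. Then for every $t\ge0$,
\[
F(\nu S^t)\ \ge\ F(\nu)+\nu S^t\bigl(B(u,\delta)\bigr)\cdot
\frac1{n^2}\log\frac{Z(B(u,\delta))}{Z(B(u_0,3\delta))}.
\]
\end{proposition}

\begin{proof}
Write $B_0=B(u_0,\delta)$, $B_0^+=B(u_0,3\delta)$ and $B=B(u,\delta)$. Let $m$ be
the measure $W\,1_{B_0}$. By \eqref{eq:balance}, $mS^t(h)=W(h)\,R^t(h,B_0)$. The
log-sum inequality gives
\[
-n^2F(\nu)=\sum_h\nu(h)\log\frac{\nu(h)}{m(h)}
\ \ge\ \sum_h\nu S^t(h)\log\frac{\nu S^t(h)}{W(h)\,R^t(h,B_0)} .
\]
Equivalently,
\begin{equation}
\label{eq:return}
n^2F(\nu S^t)\ge n^2F(\nu)+\E_{\nu S^t}\bigl[-\log R^t(h,B_0)\bigr].
\end{equation}

Let $h,\tilde h\in B$, so that $\|h-\tilde h\|_\infty\le2\delta n$. Run the backward
process from both with the same coins. By Proposition~\ref{prop:contract}, if the
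first copy ends in $B_0$ then the second ends in $B_0^+$. Thus
$R^t(h,B_0)\le R^t(\tilde h,B_0^+)$. Multiply by $W(\tilde h)$, sum over
$\tilde h\in B$, and use \eqref{eq:balance} once more:
\[
Z(B)\,R^t(h,B_0)\le\sum_{\tilde h\in B}W(\tilde h)\,R^t(\tilde h,B_0^+)
=\sum_{h_0\in B_0^+}W(h_0)\,S^t(h_0,B)\le Z(B_0^+).
\]
So the integrand in \eqref{eq:return} is at least $\log\bigl(Z(B)/Z(B_0^+)\bigr)$ on
$B$. It is nonnegative everywhere else.
\end{proof}

\section{Identification of the Free Energy}
\label{sec:identification}

We are now in the setting of Theorem~\ref{thm:entropy}. Let $u_0$ be the initial
profile, and let $\nu_t$ be the law of $h_t=h^n_t$. The initial law has no entropy
at all. We first show that this deficit is made up within a microscopic time, and
then that it never reappears.

\subsection{Short times}

\begin{proposition}
\label{prop:short}
There are times $\tau=\tau_n$ with $1\le\tau\le\min(t_n,\sqrt n)$ such that
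$\liminf F(\nu_\tau)\ge\cE(u_0)$.
\end{proposition}

\begin{proof}
Put $T=\lfloor\min(t_n,\sqrt n)\rfloor$. Since $F$ is bounded,
Proposition~\ref{prop:production} gives $\sum_{t=1}^TD(\nu_t)\le C$. Choose
$\tau\in[1,T]$ with $D(\nu_\tau)\le C/T$. This bound tends to $0$.

Fix $\epsilon>0$. By parts (b) and (d) of Proposition~\ref{prop:boxes}, there is a
constant $K$ with the following property. For all large $n$, some law
$\tilde\nu_0$ carried by the functions within distance $K$ of $h^n$ satisfies
$F(\tilde\nu_0)\ge\cE(u_0)-\epsilon$.

Run a second process $\tilde h_t$, with law $\tilde\nu_t$, from $\tilde\nu_0$ and
with the same coins as $h_t$. Then $\|h_t-\tilde h_t\|_\infty\le K$ at all times. The
law $\nu_\tau$ is odd-balanced. Using in turn Propositions~\ref{prop:reverse},
\ref{prop:boxes}(c), \ref{prop:boxes}(a) and~\ref{prop:production}, we find for
every $r$ that
\begin{align*}
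F(\nu_\tau)&\ge\E\,\Theta_r(h_\tau)-\epsilon_{r,n}-C_rD(\nu_\tau)\\
&\ge\E\,\Theta_r(\tilde h_\tau)-\omega_K(r)-\epsilon_{r,n}-C_rD(\nu_\tau)\\
&\ge F(\tilde\nu_\tau)-\omega_K(r)-2\epsilon_{r,n}-C_rD(\nu_\tau)\\
&\ge\cE(u_0)-\epsilon-\omega_K(r)-2\epsilon_{r,n}-C_rD(\nu_\tau).
\end{align*}
Let $n\to\infty$, then $r\to\infty$, and then $\epsilon\to0$.
\end{proof}

\subsection{Conclusion of Proof}
\label{subsec:finish}

Fix $\delta>0$. Since $\tau=o(n)$ and each round moves the heights by at most $5$,
the law $\nu_\tau$ is carried by $B(u_0,\delta)$ for large $n$. By the remark after
Proposition~\ref{prop:contract}, $\nu_{t_n}(B(u,\delta))\to1$. Apply
Proposition~\ref{prop:key} to the evolution from time $\tau$ to time $t_n$:
\[
F(\nu_{t_n})\ge F(\nu_\tau)+n^{-2}\log Z(B(u,\delta))
-n^{-2}\log Z(B(u_0,3\delta))-o(1).
\]
Let $n\to\infty$ and then $\delta\to0$. Propositions~\ref{prop:short}
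and~\ref{prop:tubes} give
\[
\liminf F(\nu_{t_n})\ge\cE(u_0)+\cE(u)-\cE(u_0)=\cE(u).
\]
The opposite inequality is part of Proposition~\ref{prop:criterion}. This proves
Theorem~\ref{thm:entropy}, and with it Theorems~\ref{thm:main}
and~\ref{thm:ergodic}.

\section{Introducing Periodic Weights}
\label{sec:weights}

Now let $w$ be any positive $\Gamma$-periodic function on the edges of $\Z^2$, and
give a domino the weight of the edge it covers. Write $\sigma_w$ and $\mu^w_s$ for
the corresponding free energy and Gibbs measures. These models can have gaseous
phases as well as liquid ones \cite{KOS}. Shuffling extends to them, but the
weights now change with time \cite{Propp,CT2}.

At an even vertex $v$, let $\alpha_v$ be the product of the weights of the two
vertical edges, let $\beta_v$ be the product for the two horizontal edges, and put
$\Delta_v=\alpha_v+\beta_v$. In \eqref{eq:forward} and \eqref{eq:backward}, replace
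$p$ by $\alpha_v/\Delta_v$. The new weight of each edge at $v$ is the old weight of
the opposite edge, multiplied by $\bar\Delta/\Delta_v$, where $\bar\Delta$ is the
geometric mean of $\Delta_v$ over a period. The weights are then translated along
with the tiling. Let $w_t$ be the weights after $t$ rounds.

\begin{theorem}
\label{thm:weights}
For every choice of periodic initial weights, Theorem~\ref{thm:main} holds with
$\mu_{\nabla u(y)}$ replaced by $\mu^{w_{t_n}}_{\nabla u(y)}$. If the initial law is
$\Gamma$-invariant and ergodic, with non-extremal slope $s$, then
$\E\,\varphi(\eta_t)-\mu_s^{w_t}(\varphi)\to0$ for every function $\varphi$ of
finitely many dominoes.
\end{theorem}

Let $W_t$ be the weight of a tiling of the torus at time $t$, and let $S_t$ and
$R_t$ be the kernels of the round from time $t$ to time $t+1$. Omit the factor
$\bar\Delta$ for a moment. In each row of the table, the old weight at $v$ times
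the forward probability then equals $\Delta_v$ times the new weight times the
backward probability. There are as many dominoes as even vertices, so restoring
$\bar\Delta$ cancels the product of the $\Delta_v$. Hence
\begin{equation}
\label{eq:balance2}
W_t(h)\,S_t(h,h')=W_{t+1}(h')\,R_t(h',h).
\end{equation}
This computation uses only height differences. So it holds for all tilings of a
torus, whether or not their heights are periodic.

We also need to know that the weights do not degenerate. A {\bf gauge change}
multiplies the four sides of each unit square by a positive factor, the factors
being $\Gamma$-periodic with product $1$ over a period. It affects neither $W_t$
nor the Gibbs measures. The following fact also appears in \cite{CT2}, where it
comes from the invariance of the spectral curve.

\begin{proposition}
\label{prop:compact}
There is a compact set $\cW$ of positive periodic weights such that every $w_t$ is
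a gauge change of a member of $\cW$.
\end{proposition}

\begin{proof}
The tilings of $\Z^2/\Gamma$ are the perfect matchings of a 4-regular bipartite
graph. By \eqref{eq:balance2} their total weight does not depend on $t$, so each
weight is bounded above. The product of all the edge weights is also independent
of $t$, directly from the update rule. By K\H{o}nig's theorem, the complement of any
matching splits into three matchings. So the weight of each matching is bounded
below as well.

Thus the linear map that sends $\log w_t$ to the log-weights of the matchings
takes bounded values, and $\log w_t$ is bounded modulo its kernel. The convex hull
of the matchings consists of all nonnegative edge functions with sum $1$ around
each square, and it contains the constant $\frac14$. Hence an element of the kernel
is orthogonal to every edge function with sum $0$ around each square, and to the
constants. This means that it is the logarithm of a gauge change.
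\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
At time $t$, compute $F$, $D$, $Z$ and $\Theta_r$ with the representative of $w_t$
in $\cW$. Changing the logarithms of the weights by at most $\epsilon$ changes each
of $F$, $\Theta_r$, $\Phi$, $\sigma$ and $n^{-2}\log Z(B)$ by $O(\epsilon)$. Since
$\cW$ is compact, the estimates of section~\ref{sec:counting} therefore hold
uniformly over $\cW$. The compactness argument for \eqref{eq:onebox} also applies
with the weights varying in $\cW$. Proposition~\ref{prop:contract} is unchanged.

Propositions~\ref{prop:production} and~\ref{prop:key} follow from
\eqref{eq:balance2} exactly as before. In the latter, the numerator is computed
with the final weights and the denominator with the initial weights. The proof of
Proposition~\ref{prop:short} then shows that
$\liminf F(\nu_\tau)\ge\int\sigma_{w_0}(\nabla u_0)$.

In section~\ref{subsec:finish}, the tube $B(u_0,3\delta)$ now carries the weights of
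time $\tau$. Let $Z_t$ denote total weight at time $t$. By \eqref{eq:balance2} and
the bound of $5$ on the change in one round,
\[
Z_\tau(B(u_0,3\delta))\le Z_0(B(u_0,4\delta))
\]
for large $n$. Pass to a subsequence along which the representatives of $w_{t_n}$
converge to some $w\in\cW$. The computation of section~\ref{subsec:finish} gives
$F(\nu_{t_n})\to\int\sigma_w(\nabla u)$. Proposition~\ref{prop:criterion}, applied
with the weights $w$, gives local convergence to $\mu^w_{\nabla u(y)}$.

Finally, $\mu^{w_{t_n}}_s\to\mu_s^w$ for each non-extremal $s$. Indeed, $\Phi$ is
upper semicontinuous on $\Gamma$-invariant laws, so any limit point has slope $s$
and free energy $\sigma_w(s)$, and (ii) identifies it. The reductions in
section~\ref{sec:reduction} that lead to Theorems~\ref{thm:main}
and~\ref{thm:ergodic}(a) apply as written. (In the first of them we reflect the
heights but not the weights.)
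\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Under shuffling, a tiling forgets its microscopic pattern after a microscopic
time, wherever its slope is non-extremal. From then on it is described by its shape
and by the Gibbs measures, and shocks do not disturb this description. Combining
Theorem~\ref{thm:entropy} with Proposition~\ref{prop:production} also gives a second
law for the macroscopic evolution on the torus: the quantity $\cE(u)$ is a
non-decreasing function of time.

The only features of the dynamics used in Proposition~\ref{prop:key} are the
balance relation \eqref{eq:balance} and the contraction property of the reversed
process. The proposition therefore holds for any interface dynamics with these
two features, in any dimension. It is natural to ask whether the rest of the
argument extends to the continuous-time processes of \cite{BF,Toninelli}, whose
jumps have unbounded range.

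Three questions remain for shuffling itself. First, Theorem~\ref{thm:main} gives
convergence in measure with respect to the position $y$. We expect convergence at
every point near which the solution is smooth and the slope is non-extremal, but
we have not proved it. Second, we do not know when oscillations of intermediate
wavelength die out by time $nt$, so that the regularity hypothesis could be
dropped at macroscopic times. Third, our estimates have precision $o(n^2)$ in the
entropy. This is enough to identify local statistics, but it is far too coarse to
describe the fluctuations of the height.

\end{document}
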